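# Anderson Localization along Grain Boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two copies of a periodic crystal, rotated against each other by an angle $\theta$, are joined along a line. We study the spectral type of the surface states that appear in the gaps of the crystal. For any real-analytic potential and almost every $\theta$, each gap splits into two parts. On an open set the spectrum is dense pure point, with exponentially decaying eigenfunctions and dynamical localization. The complement is an essential support of the absolutely continuous spectrum. At small angles this complement meets any given compact part of the gap in measure at most $e^{-c/\theta}$.

## Introduction

Most crystalline solids consist of grains, that is, of periodic pieces with different orientations. The boundary between two grains binds states at energies which are forbidden inside the grains. Whether these states can travel along the boundary depends on their spectral type. We study this question in the model of Hempel and Kohlmann [HK1, HK2]. Let $V\colon\mathbb R^2\to\mathbb R$ be $\mathbb Z^2$-periodic, let $M_\theta$ be the rotation by $\theta\in(0,\pi/2)$, write $\mathbf x=(x,y)$, and put

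$$
R_\theta=-\Delta+V_\theta,\qquad V_\theta(\mathbf x)=\begin{cases}V(\mathbf x),&x\ge0,\\ V(M_{-\theta}\mathbf x),&x<0.\end{cases}\tag{0.1}
$$

Throughout, $V$ is real-analytic and $(a,b)$ is a spectral gap of $H=-\Delta+V$ with $a>\inf\sigma(H)$.

It is shown in [HK1], for Lipschitz potentials, that $\sigma(R_\theta)$ becomes dense in $(a,b)$ as $\theta\to0$. Gontier [G] proved that the gaps of a half-crystal with an incommensurate cut are filled completely. The nature of this spectrum is left as an open problem in [HK1; Remark 0.2(ii) and Section 5]. The only information given there is that, by [DS], there is no singular continuous part at the countably many angles where the boundary is periodic. Amenoagbadji and Weinstein [AW] recently pointed out again that these works do not determine the spectral type. They treat a different model, a honeycomb domain wall without time-reversal symmetry, for which they announce extended edge states.

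We say that $R_\theta$ is *localized* on an open set $\mathcal G$ if the following hold.

- The spectrum in $\mathcal G$ is pure point, and the eigenvalues are dense in $\mathcal G$.
- The corresponding eigenfunctions decay exponentially in all directions.
- For compact $I\subset\mathcal G$, compactly supported $\psi\in L_2(\mathbb R^2)$ and all $k\ge0$,
$$\sup_{t\in\mathbb R}\big\||\mathbf x|^ke^{-itR_\theta}\mathbf 1_I(R_\theta)\psi\big\|<\infty.$$

**0.1. Theorem.** *Let $J\subset(a,b)$ be a compact interval. There are $c,\theta_0>0$ such that, for almost every $\theta\in(0,\theta_0)$, the operator $R_\theta$ is localized on an open set $\mathcal G\subset J$ with*
$$|J\setminus\mathcal G|\le e^{-c/\theta}.$$
*Every eigenfunction with eigenvalue in $\mathcal G$ satisfies $|u(\mathbf x)|\le C_ue^{-c|\mathbf x|}$.*

**0.2. Theorem.** *For almost every $\theta\in(0,\pi/2)$ there is an open set $\mathcal G_\theta\subset(a,b)$ on which $R_\theta$ is localized and whose complement in $(a,b)$ is an essential support of the absolutely continuous spectrum of $R_\theta$ in $(a,b)$.*

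**0.3. Remarks.** (i) There is no condition on the size of $V$ or of the gap. The decay rate in Theorem 0.1 does not depend on $\theta$.

(ii) By Theorem 0.2, an interval without absolutely continuous spectrum has an open subset of full measure on which $R_\theta$ is localized.

(iii) We do not prove that the exceptional set in Theorem 0.1 is empty, and we do not treat non-analytic potentials; cf. Section 7.

The mechanism behind Theorem 0.1 is simple. At a small angle, the two lattices are almost in register along stretches of length of order $1/\theta$, and these stretches make up a fixed fraction of the boundary. There the sample is nearly a perfect crystal, so each stretch is a tunnel barrier for energies in the gap. Barriers were used in a related way in [SS], and exponentially small sets of energies are excluded in [ShS].

To pass from barriers to eigenfunctions we follow the general plan of Bourgain and Goldstein [BG, B], which was extended to finite strips in [BJ, HS]. Two new steps are needed.

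First, the transversal space has infinite dimension, and a finite box has spurious edge states. We replace transfer matrices by Fuglede–Kadison determinants [FK] of a positive operator, and we detect localization by an imaginary gauge field. The latter idea comes from [HN, GK]; such determinants serve as a diagnostic for a ladder model in [W].

Second, the boundary is quasi-periodic with frequency vector $(\sin\theta,\cos\theta)$. This vector lies on a curve, which is a null set for the frequency elimination in [BG]. The fixed-frequency method of [CSZ] is perturbative and concerns a one-dimensional phase. We therefore prove an elimination lemma for frequencies on a circle.

Section 1 reduces the problem to an operator on a strip. Section 2 introduces a criterion for localization and derives Green's function estimates from it. Section 3 contains the elimination lemma, and Section 4 proves localization under the criterion. The criterion is verified at small angles in Section 5, and away from the absolutely continuous spectrum in Section 6. The Appendix supplies the auxiliary fact that the gap is contained in the spectrum.

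## 1. Reduction to an operator on a strip

Fix a compact interval $J\subset(a,b)$. Constants $C,c$ may depend on $V$, $J$ and on parameters that have been fixed; exponents as in $N^C$ are absolute. The trace and Hilbert–Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$, and $Q_L=(-L,L)^2$. We let $\chi_q$, $P_n$ and $w$ denote the indicator functions of $q+[0,1)^2$, of $\{n\le y<n+1\}$ and of $\{|x|<1\}$, where $q\in\mathbb Z^2$ and $n\in\mathbb Z$.

For $z\in\mathbb T^2=\mathbb R^2/\mathbb Z^2$, define $V_{\theta,z}$ as in (0.1) with $V(M_{-\theta}\mathbf x+z)$ on the left. Put $R(z)=-\Delta+V_{\theta,z}$ and $G(E)=G_z(E)=(R(z)-E)^{-1}$. Translation by $1$ in $y$ transforms $R(z)$ into $R(z+\omega)$, where
$$\omega=\omega(\theta)=(\sin\theta,\cos\theta).$$
Operator families with this property are called *covariant*.

Let $\Theta_{\gamma,N}$ be the set of angles with
$$\operatorname{dist}(k\cdot\omega,\mathbb Z)\ge\gamma|k|^{-5},\qquad k\in\mathbb Z^2,\quad 0<|k|\le N,\tag{1.1}$$
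and put $\Theta_\gamma=\bigcap_N\Theta_{\gamma,N}$ and $\Theta=\bigcup_{\gamma>0}\Theta_\gamma$. For each $k\neq0$, the angles with $\operatorname{dist}(k\cdot\omega,\mathbb Z)<\varepsilon$ have measure $O(\sqrt\varepsilon)$. Hence $\Theta$ has full measure. For $\theta\in\Theta$ the shift by $\omega$ is minimal and uniquely ergodic.

**1.1. Lemma.** *There are $\rho,\kappa\in(0,1)$ with the following property. Let $W_0$ be a rotated and translated copy of $V$, or let $W_0=V_{\theta,z}+isw$ with $s\in\{1,2\}$. If $\|W-W_0\|_\infty\le\rho$ and $E\in\mathcal U:=\{E\in\mathbb C:\operatorname{dist}(E,J)<\rho\}$, then $-\Delta+W-E$ is invertible and*
$$\|\chi_q(-\Delta+W-E)^{-1}\chi_{q'}\|_2\le Ce^{-\kappa|q-q'|}.\tag{1.2}$$

**Proof.** Let $E\in J$ and $(R(z)\pm isw-E)u=f$. Taking imaginary parts gives $\|wu\|^2\le\|f\|\|u\|$. Now cut $u$ off smoothly in $\frac14<|x|<\frac12$. The gap of $H$ and interior elliptic estimates give $\|u\|\le C(\|f\|+\|wu\|)$. Thus $\|u\|\le C\|f\|$.

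So in both cases $-\Delta+W_0-E$ has a uniformly bounded inverse. A Neumann series and the Combes–Thomas argument give (1.2) in operator norm. The resolvent identity with $(-\Delta+1)^{-1}$, whose blocks are Hilbert–Schmidt, completes the proof. $\square$

Let $G_s=(R(z)+isw-E)^{-1}$ for $s=1,2$. On $L_2(\{|x|<1\})$ we define
$$K=iwG_1w,\qquad A=1-K^2,\qquad T(z,E)=A(\bar z,\bar E)^*A(z,E).$$
These families are covariant. They are holomorphic in $E\in\mathcal U$ and in $z\in\mathcal D$, where $\mathcal D$ is a fixed complex neighbourhood of $\mathbb T^2$. For real arguments, $T=A^*A\ge0$.

Fix $0<g\le\kappa/6$ and put $\delta=g/100$. By (1.2),
$$\|P_n(A-1)P_{n'}\|_1+\|P_n(T-1)P_{n'}\|_1\le Ce^{-3g|n-n'|}.\tag{1.3}$$
By the resolvent identity these blocks are continuous in $(\theta,z,E)$ in trace norm. For real $z$ and non-real $E$ it also gives
$$A^{-1}=(1+iwGw)(1-iwG_2w).\tag{1.4}$$

If $u$ is a polynomially bounded solution of $R_\theta u=Eu$ with $E\in J$, then $u=iG_1wu$. Writing $u_n=\|P_nwu\|$, we get
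$$T(0,E)wu=0,\qquad \|\chi_qu\|\le C\sum_ne^{-\kappa|q-(0,n)|}u_n.\tag{1.5}$$

We will also need an inequality for non-real $E\in\mathcal U$. Let $\zeta_n(y)$ be translates of a fixed smooth step, equal to $0$ for $y\le n-1$ and to $1$ for $y\ge n$. Let $u=G(E)P_{n'}f$ and $m(n)=\|u\|_{L_2(y>n)}$. For $n\ge n'+3$ we have $\zeta_nu=G(E)[-\Delta,\zeta_n]u$, and therefore
$$m(n)\le C\,\|G(E)P_{n-1}\|\,\|u\|_{L_2(n-2<y<n+1)}.\tag{1.6}$$
Since $G(E)$ equals its transpose, $\|P_nGP_{n'}\|$ is symmetric in $n$ and $n'$.

## 2. Determinants and Green's function estimates

The formula $\tau(X)=\int_{\mathbb T^2}\operatorname{tr}P_0X(z)P_0\,dz$ defines a semifinite trace on bounded covariant families. We write $X_N$ for the compression of $X$ to the range of $P_0+\dots+P_{N-1}$. We also write $X^g=e^{gY}Xe^{-gY}$, where $Y=\sum nP_n$.

A covariant family $B$ is *admissible* if the blocks $P_n(B-1)P_{n'}$ are continuous in $z$ and decay exponentially, both in trace norm. Then $B-1\in L_1(\tau)$ and $\|(B-1)_N\|_1\le CN$. Put
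$$\varphi(B)=\tau(\log B^*B)\in[-\infty,\infty),\qquad a_N=\int_{\mathbb T^2}\log\det(B^*B)_N\,dz,\quad a_0=0 .$$
Along a smooth path of invertible families,
$$\tfrac{d}{dt}\varphi(B)=2\operatorname{Re}\tau(B^{-1}\dot B).\tag{2.1}$$

**2.1. Lemma.** *The sequence $a_N$ is concave. For $\theta\in\Theta$ we have in addition:*

*(a) If $F(t)=\log\max(t,\varepsilon)$ with $0<\varepsilon<1$, then $N^{-1}\operatorname{tr}F((B^*B)_N)\to\tau(F(B^*B))$ uniformly in $z$. Suppose that the blocks depend continuously on $\theta$ and further parameters, with uniform decay. Then any prescribed accuracy holds for all large $N$ on a fixed neighbourhood of the given parameters.*

*(b) $a_N/N$ decreases to $\varphi(B)$.*

*(c) If $B$ is holomorphic in $E$, with uniform decay, then $\varphi(B)$ is subharmonic in $E$ or identically $-\infty$.*

**Proof.** Let $f_N(z)=\log\det(B^*B)_N(z)$. The Hadamard–Fischer inequalities for positive matrices extend to Fredholm determinants by approximation. They give
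$$\iota_N(z):=f_N(z)+f_N(z+\omega)-f_{N+1}(z)-f_{N-1}(z+\omega)\ge0\tag{2.2}$$
and
$$f_N(z)\le C+\min\{f_{N-1}(z),f_{N-1}(z+\omega)\}.\tag{2.3}$$
Concavity follows from (2.2).

(a) Write $F(t)=(t-1)F_1(t)$. Replacing $F_1$ by a nearby polynomial changes both sides by at most $C$ times the uniform error. For a polynomial, the trace is a Birkhoff sum of a continuous function, up to $O(1)$, so unique ergodicity applies. For the last claim, split the sum into blocks of a fixed large length.

(b) Jensen's inequality in an eigenbasis of $(B^*B)_N$ gives $f_N\ge\operatorname{tr}(\log B^*B)_N$. Hence $a_N\ge N\varphi(B)$. The opposite bound in the limit follows from (a) with $\varepsilon\to0$.

(c) For a projection $Q$ of finite rank $d$, the determinant of $QB^*BQ$ on $\operatorname{Ran}Q$ equals $\|\bigwedge^dBQ\|^2$. Its logarithm is subharmonic. This property survives the limit in $Q$, integration over $z$, and the decreasing limit in (b). $\square$

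For $\theta\in\Theta$ and $E\in\mathcal U$ we define
$$\Phi(E)=\varphi(A),\qquad \Psi_g(E)=\tfrac12\big(\varphi(A^g)+\varphi(A^{-g})\big).$$
Both functions are subharmonic and bounded above, uniformly in $\theta$ and $g$. By (1.4) and (2.1), $\Phi$ is harmonic off the real axis. We call an interior point $E$ of $J$ **$g$-insulating** if
$$\Phi(E)>-\infty\quad\text{and}\quad\Psi_g(E)<\Phi(E)+\delta.\tag{2.4}$$

**2.2. Lemma.** *Let $E\in\mathcal U$ be non-real. If $\|P_nG_z(E)P_{n'}\|\le C'e^{-2g|n-n'|}$ for some $C'$ and all $z,n,n'$, then $\Psi_g(E)=\Phi(E)$.*

**Proof.** By (1.4), $A^t$ is invertible for $|t|\le g$. By (2.1), the derivative of $\varphi(A^t)$ is $2\operatorname{Re}\tau((A^{-1}[Y,A])^t)$. Conjugation by $e^{tY}$ does not change diagonal blocks, so this derivative is constant. Thus $\varphi(A^t)$ is affine in $t$. $\square$

The next lemma is of a standard type [B, GS]. We use two facts from one variable [B; Ch. 4].

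- A bounded subharmonic function on an annulus has Fourier coefficients $O(1/|k|)$ on the middle circle.
- Cartan's estimate: if $v\le0$ is subharmonic on the unit disc and $v(0)\ge-\mu$, then $|\{t\in[-\frac12,\frac12]:v(t)<-s\mu\}|\le Ce^{-cs}$.

**2.3. Lemma.** *Let $v\le L$ be plurisubharmonic on $\mathcal D$, with mean $\langle v\rangle$ on $\mathbb T^2$, and let $\sigma=1/50$.*

*(a) If $v\ge-L$ at some real point, then $\|v\|_{L_2(\mathbb T^2)}\le CL$.*

*(b) If $v\ge-L$ on $\mathcal D$, $\|v(\cdot+\omega)-v\|_{L_1(\mathbb T^2)}\le L/N$ and $\theta\in\Theta_{\gamma,N}$, then $|\{v<\langle v\rangle-\delta\}|\le e^{-N^\sigma}$ for $N\ge N_0(L,\gamma,\delta)$.*

**Proof.** Part (a) follows from Cartan's estimate along a chain of discs, applied in one variable after the other.

For (b), the Fourier bound in each variable shows that the modes with $|k|>N^{1/7}$ contribute $O(N^{-1/7})$ to $\|v\|_{L_2}^2$. The other non-zero modes satisfy $|\hat v(k)|\le C|k|^5/N$ by (1.1). Hence $\|v-\langle v\rangle\|_{L_2}\le r^3$ with $r=CN^{-1/42}$.

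Consider the annulus $0<\operatorname{Im}z_j<c$ and a point at height $r$. Its harmonic measure has density $O(1/r)$ on the real circle and mass $O(r)$ on the other circle. Apply this to $(v-\langle v\rangle)_+$ in both variables. We get $v\le\langle v\rangle+Cr$ where $|\operatorname{Im}z_1|=|\operatorname{Im}z_2|=r$. By the maximum principle the same holds for $|\operatorname{Im}z_j|\le r$.

By Chebyshev's inequality, every real disc of radius $r/4$ contains a point where $v\ge\langle v\rangle-r$. Cartan's estimate along the lines through such points gives $|\{v<\langle v\rangle-\delta\}|\le Ce^{-c\delta/r}$. $\square$

**2.4. Proposition.** *Let $\theta_*\in\Theta_\gamma$, let $E_*$ be $g$-insulating for $\theta_*$, and put $\Phi_*=\Phi(E_*)$. There are an open rectangle $I'\times I\ni(\theta_*,E_*)$ and $N_0$ such that, for $(\theta,E)\in I'\times I$, $N\ge N_0$ and $z\in\mathbb T^2$,*
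$$\|T_N^{-1}\|\le\|(T_N^{-1})^{\pm g}\|\le e^{N(\Phi_*+2\delta)}/\det T_N\tag{2.5}$$
*whenever $\det T_N\neq0$. If also $\theta\in\Theta_{\gamma,N}$, then*
$$|\{z:\det T_N(z)<e^{N(\Phi_*-2\delta)}\}|\le e^{-N^\sigma}.\tag{2.6}$$
*Moreover, the $g$-insulating energies for $\theta_*$ form an open set.*

**Proof.** (1) The first inequality in (2.5) holds because $T_N^{-1}$ is self-adjoint and similar to $(T_N^{-1})^{\pm g}$. Put $B_\pm=A^{\pm g}(P_0+\dots+P_{N-1})$ and $W_\pm=\max(B_\pm^*B_\pm,\varepsilon)^{1/2}$. Then
$$(T_N)^g=B_-^*B_+=W_-ZW_+,$$
where $Z$ is a contraction and $Z-1$ is trace class. All singular values of $Z$ are at most $1$, so $\|Z^{-1}\|\,|\det Z|\le1$. Hence
$$\|(T_N^{-1})^g\|\det T_N\le\varepsilon^{-1}\det W_+\det W_- .$$
Choose $\varepsilon$ small. Lemma 2.1(a) and (2.4) then give (2.5) near $(\theta_*,E_*)$. The case $-g$ follows by taking adjoints.

(2) Let $f_N=\log\det T_N$, $a_N=\int f_N$ and $d_N=a_N-a_{N-1}$. Suppose that
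$$d_N\ge\Phi_*-\delta\tag{2.7}$$
and that $\theta\in\Theta_{\gamma,N}$. By (2.3), the functions $C+f_{N-1}-f_N$ and $C+f_{N-1}(\cdot+\omega)-f_N$ are non-negative. Their integrals equal $C-d_N$, so $\|f_N(\cdot+\omega)-f_N\|_{L_1}\le C$.

We can therefore apply Lemma 2.3(b) to $v=\max(N^{-1}\log|\det T_N|,\,d_N-1)$. Its mean is at least $a_N/N\ge d_N$. This proves (2.6) under the assumption (2.7).

(3) Under the same assumptions we show that $d_N-d_{N+1}\le N^{-2}$ for large $N$. This step plays the role of the avalanche principle of [GS].

Let $z$ and $z+\omega$ both lie outside the set in (2.6). By (2.3) and (2.5), the compressions of $T(z)$ to the strips $[0,N-1]$, $[1,N]$ and $[1,N-1]$ have inverses of norm at most $Ce^{4\delta N}$. The same holds after conjugation by $e^{\pm gY}$. Eliminate the strips $[1,N-1]$ from $T_{N+1}$. The Schur complement has the form
$$\begin{pmatrix}S&X\\X^*&S'\end{pmatrix},\qquad\|S^{-1}\|+\|S'^{-1}\|\le Ce^{4\delta N},\qquad\|X\|_1\le Ce^{(4\delta-g)N},$$
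where the last bound uses (1.3). Consequently,
$$\iota_N(z)=-\log\det(1-S^{-1}XS'^{-1}X^*)\le e^{-gN}.$$
In particular $f_{N+1}(z)\ge-CN$, so Lemma 2.3(a) gives $\|\iota_N\|_{L_2}\le CN$. Thus
$$d_N-d_{N+1}=\int\iota_N\le e^{-gN}+CNe^{-N^\sigma/2}\le N^{-2}.$$

(4) At $(\theta_*,E_*)$ we have $d_N\ge\Phi_*$ for all $N$, by Lemma 2.1. For fixed $N$, the functions $f_N$ are bounded in $L_2$ near this point, by Lemma 2.3(a). Hence $a_N$ is continuous there.

Choose $N_0$ large, and then shrink the rectangle so that $d_{N_0}\ge\Phi_*-\delta/2$ on it. Step (3) gives (2.7) by induction on $N$, and (2.6) follows.

The same argument works with any smaller number in place of $\delta$ in (2.7). It shows that $\Phi=\lim d_N$ is lower semicontinuous at $E_*$. Since $\Psi_g$ is upper semicontinuous, (2.4) persists near $E_*$. $\square$

## 3. Elimination of frequencies on a circle

A semi-algebraic set has *degree at most $B$* if it is described by at most $B$ polynomial conditions of degree at most $B$. We always assume $B\ge2$. For the angle we use the variable $\tan(\theta/2)$, but measures refer to $\theta$.

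In a fixed number of variables, the following facts are standard [BPR], [B; Ch. 9].

- A bounded number of projections, closures and Boolean operations leads to sets of degree at most $B^C$.
- Such sets have at most $B^C$ connected components.
- Semi-algebraic maps are smooth off a closed null set.

The boundary of a semi-algebraic set $D\subset[-3,3]^2$ of degree $B$ has length at most $B^C$. So $D$ meets at most
$$|D|\varepsilon^{-2}+B^C\varepsilon^{-1}\tag{3.1}$$
squares of a grid of mesh $\varepsilon\le1$.

**3.1. Lemma.** *Let $S\subset[0,\pi/2]\times[-1,1]^2$ be semi-algebraic of degree at most $B$, with volume $|S|\le M^{-9}$, where $M\ge M_0(\gamma)$. Consider the $\theta\in\Theta_\gamma$ for which*
$$(\theta,\,n\omega(\theta)-m)\in S\quad\text{for some }n\in\mathbb Z\cap[M,2M]\text{ and }m\in\mathbb Z^2 .$$
*These angles form a set of measure at most $B^CM^{-1/27}$.*

**Proof.** We may assume that $S$ is closed. For real $n\in[M,2M]$ and $m\in\mathbb R^2$, let $\Gamma_{n,m}=\{\theta:(\theta,n\omega(\theta)-m)\in S\}$. This set has diameter $O(1/M)$ and consists of at most $B^C$ intervals. It is non-empty for only $O(M^2)$ integer triples $(n,m)$. Put $h=M^{-3}$ and
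$$\mathcal T=\{(\theta,n,m)\in\mathbb R^4:M\le n\le2M,\ [\theta,\theta+h]\subset\Gamma_{n,m}\}.$$
For all integer triples, remove a piece of length $h$ from the right end of each interval. This costs measure at most $B^C/M$. It therefore suffices to consider angles with $(\theta,n,m)\in\mathcal T$ for an integer triple.

On $\mathcal T$ we write $\omega'=d\omega/d\theta$ and
$$z=n\omega-m=p\omega+q\omega',\qquad p=n-m\cdot\omega,\qquad q=-m\cdot\omega' .$$
Note that $|p|,|q|\le2$.

(1) Let $D_1$ and $D_2$ be the images of $\mathcal T$ under the maps $(\theta,n/M)$ and $(\theta,p)$. We claim that
$$|D_1|+|D_2|\le B^C/M.\tag{3.2}$$
The argument combines a semi-algebraic selection with a volume count, as in [KR].

Let $D$ be one of the two sets, with coordinates $(\theta,\xi)$. Take the lexicographically least point of each fibre of the compact set $\mathcal T$. This defines a semi-algebraic map $(\theta,\xi)\mapsto(n,m)$ of degree at most $B^C$. The map
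$$(\theta,\xi,\phi)\mapsto(\phi,\,n\omega(\phi)-m),\qquad\theta\le\phi\le\theta+h,$$
takes values in $S$. Up to sign, its Jacobian is
$$\mathcal J(\phi)=(n_\theta\omega(\phi)-m_\theta)\wedge(n_\xi\omega(\phi)-m_\xi)=m_\theta\wedge m_\xi+(n_\theta m_\xi-n_\xi m_\theta)\wedge\omega(\phi).$$
Regular preimages are isolated, so each point has at most $B^C$ of them. By the area formula, the integral of $|\mathcal J|$ is at most $B^C|S|$.

Now $\mathcal J$ is a trigonometric polynomial of degree one in $\phi$. Its integral in modulus over an interval of length $h$ is therefore at least $ch^3$ times the size of its coefficients. Since $h^{-3}|S|\le1$, we obtain
$$\int_D\big(|m_\theta\wedge m_\xi|+|n_\theta m_\xi-n_\xi m_\theta|\big)\le B^C.\tag{3.3}$$
The functions $z$ and $q$ are bounded and semi-algebraic. By the one-dimensional area formula, their first derivatives have $L_1(D)$-norm at most $B^C$.

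If $\xi=n/M$, then $n_\theta=0$ and $n_\xi=M$, so (3.3) bounds $\int_D|m_\theta|$. Since $n\omega'=m_\theta+z_\theta$, we get $M|D_1|\le B^C$.

If $\xi=p$, then
$$|\mathcal J(\theta)|=|(z_\theta-n\omega')\wedge z_\xi|=|n-p-q_\theta-qq_\xi|.$$
Hence $M-2\le|\mathcal J(\theta)|+|q_\theta|+2|q_\xi|$. Integration and (3.3) give $M|D_2|\le B^C$. This proves (3.2).

(2) Use the grid of mesh $\varepsilon=M^{-8/9}$. By (3.1) and (3.2), each $D_j$ meets at most $B^C/\varepsilon$ squares. Discard the grid intervals on the $\theta$-axis above which $D_1$ or $D_2$ meets more than $M^{1/27}$ squares. Their total length is at most $B^CM^{-1/27}$.

Let $(\theta_j,n_j,m_j)\in\mathcal T$, $j=1,2$, with $\theta_j\in\Theta_\gamma$ and integer $n_j,m_j$. Suppose that they project to the same square in $D_1$ and to the same square in $D_2$. Then $k=m_1-m_2$ satisfies $|k|\le CM^{1/9}$. Since $|m_2\cdot\omega'(\theta_2)|\le2$, Taylor's formula gives
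$$|k\cdot\omega(\theta_1)-(n_1-n_2)|\le|p_1-p_2|+|m_2\cdot(\omega(\theta_1)-\omega(\theta_2))|\le C\varepsilon+CM\varepsilon^2\le CM^{-7/9}.$$
For large $M$, (1.1) forces $k=0$, and then $n_1=n_2$.

So at most $M^{2/27}$ integer triples occur above each remaining interval. Each accounts for angles of measure $O(1/M)$. The total is $O(\varepsilon^{-1}M^{2/27-1})=O(M^{-1/27})$. $\square$

## 4. Localization at insulating energies

Let $R_\theta^{(L)}$ denote $-\Delta+V_\theta$ on $Q_L$ with Dirichlet boundary conditions.

**4.1. Lemma.** *Let $N$ be large and $L\ge N^2$.*

*(a) There is a semi-algebraic function $\mathcal P_N$ of degree at most $N^C$ on $[0,\pi/2]\times[0,1]^2\times J$ with $|\mathcal P_N(\theta,z,E)-\det T_N|\le e^{-cN^2}$.*

*(b) Let $d=\operatorname{dist}(E,\sigma(R_\theta^{(L)}))$. There is a semi-algebraic set $\mathcal R_{L,N}\subset[0,\pi/2]\times J$ of degree at most $L^C$ with*
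$$\{d\le e^{-N^{3/2}}\}\subset\mathcal R_{L,N}\subset\{d\le CLe^{-N^{3/2}}\}.$$

**Proof.** (a) For $|\theta-\theta_1|\le N^{-3}$, replace $V_{\theta,z}$ by $V_{\theta_1,z}$ outside $Q_{N^2}$. By (1.2) this changes $T_N$ by at most $e^{-cN^2}$ in trace norm. Since $\|T_N-1\|_1\le CN$, the determinant changes by at most $e^{-cN^2}$, with a new $c$.

By Lemma 1.1 the new determinant is holomorphic in $(\theta,z,E)$ for complex $|\theta-\theta_1|<N^{-3}$, and it is bounded by $e^{CN}$. Take its Taylor polynomials of degree $N^2$ on boxes of side $N^{-4}$.

(b) Let $\Pi$ be the spectral projection of the Dirichlet Laplacian on $Q_L$ for $[0,C_1]$, with $C_1$ large. Its rank is $O(L^2)$. Let $F(\theta,E)$ be the Schur complement of $R_\theta^{(L)}-E$ on $\operatorname{Ran}\Pi$. This matrix is holomorphic and bounded for $|\operatorname{Im}\theta|<c/L$ and $E\in\mathcal U$. For real arguments,
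$$\|F^{-1}\|\le d^{-1}\le C(1+\|F^{-1}\|).$$
Approximate $F$ within $e^{-L}$ by a piecewise polynomial matrix $\tilde F$, as in (a). Define $\mathcal R_{L,N}$ by $\|\tilde F^{-1}\|_2\ge ce^{N^{3/2}}$, including the points where $\tilde F$ is singular. By Cramer's rule this is a polynomial condition on each box. $\square$

**4.2. Theorem.** *For almost every $\theta\in\Theta$, the operator $R_\theta$ is localized on the set of $g$-insulating energies, and its eigenfunctions there are $O(e^{-g|\mathbf x|/2})$.*

**Proof.** Fix $\gamma$. Countably many rectangles from Proposition 2.4 cover all insulating pairs $(\theta,E)$ with $\theta\in\Theta_\gamma$. So it suffices to prove localization on $I$ for almost every $\theta\in I'\cap\Theta_\gamma$, for one rectangle $I'\times I$.

Let $u$ solve $R_\theta u=Eu$ with $E\in I$ and $\|\chi_qu\|\le(1+|q|)^2$. Below, the thresholds for $N$ do not depend on $u$ or $E$.

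(1) Call $n\in\mathbb Z$ *$N$-regular* if
$$\det T_N\big((n-\lfloor N/2\rfloor)\omega\big)\ge e^{N(\Phi_*-3\delta)}.$$
Let $\Lambda$ be the corresponding interval of $N$ strips centred at $n$. By (1.5), $P_\Lambda wu=-T_\Lambda^{-1}P_\Lambda TP_{\Lambda^c}wu$. By (1.3) and (2.5), a regular $n$ therefore satisfies
$$u_n\le Ce^{5\delta N}\sum_{|n'-n|\ge N/2}e^{-g|n-n'|}u_{n'}\le e^{-\delta N}\sup_{n'}e^{-g|n-n'|/2}u_{n'}.\tag{4.1}$$

(2) There is an absolute integer $\alpha\ge3$ such that, for large $N$,
$$\|u\|_{L_2(Q_N)}\ge e^{-N}\ \Longrightarrow\ (\theta,E)\in\mathcal R_{L,N}\ \text{ for some integer }L\in[N^\alpha,2N^\alpha].\tag{4.2}$$
To see this, consider the set of $z$ with $\mathcal P_{N^2}<e^{N^2(\Phi_*-5\delta/2)}$. It contains the phases of all sites that are not $N^2$-regular. It has degree at most $N^C$ and, by (2.6), measure at most $e^{-N^{2\sigma}}$.

By (3.1), a union of $O(N^2)$ translates and reflections of this set misses some square of side $N^{-C}$. By (1.1) and the Erdős–Turán–Koksma inequality, $L\omega$ lies in this square for some $L\in[N^\alpha,2N^\alpha]$, if $\alpha$ is large. We can thus choose $L$ such that all $n$ with $\big||n|-L\big|\le N^2$ are $N^2$-regular.

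By (4.1) and (1.5), $u$ then has norm at most $e^{-cN^2}$ on $Q_{L+1}\setminus Q_{L-2}$. Cutting $u$ off near $\partial Q_L$ gives $\operatorname{dist}(E,\sigma(R_\theta^{(L)}))\le Ce^{N-cN^2}$. This proves (4.2).

(3) Let $S_N$ be the set of $(\theta,z)\in(I'\cap\Theta_{\gamma,N})\times[0,1]^2$ for which there are $E\in I$ and an integer $L\in[N^\alpha,2N^\alpha]$ with
$$(\theta,E)\in\mathcal R_{L,N},\qquad\mathcal P_N(\theta,z,E)<e^{N(\Phi_*-5\delta/2)}.$$
This set has degree at most $N^C$.

For fixed $\theta$, the energies in the first condition lie within $N^Ce^{-N^{3/2}}$ of at most $N^C$ points $E_j\in I$. Since $|\partial_E\det T_N|\le e^{CN}$, the slice of $S_N$ is contained in the union of the sets (2.6) for these $E_j$. Hence $|S_N|\le N^Ce^{-N^\sigma}$.

Apply Lemma 3.1 to $S_N$ and to its reflection in $z$, with $M=N^\beta$. Here $\beta$ is an integer so large that the resulting measure is at most $N^{-2}$. By the Borel–Cantelli lemma, almost every $\theta\in I'\cap\Theta_\gamma$ admits an $N_1$ such that
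$$(\theta,\,n\omega\bmod\mathbb Z^2)\notin S_N\qquad\text{for }N\ge N_1,\quad N^\beta\le|n|\le2N^\beta.$$
Fix such a $\theta$, and take $N_1$ large.

(4) Suppose that $\|u\|_{L_2(Q_{N_2})}\ge e^{-N_2}$ for some $N_2\ge N_1$. Then the hypothesis of (4.2) holds for all $N\ge N_2$. By step (3), all $n$ with $N^\beta+N\le|n|\le2N^\beta-N$ are $N$-regular. These ranges cover all $|n|\ge n_0:=2N_2^\beta$.

For any $n$, the supremum of $e^{-g|n-n'|/2}u_{n'}$ over $n'$ is attained, since $u$ is polynomially bounded. By (4.1) it cannot be attained at $|n'|\ge n_0$, unless it is zero. Therefore
$$u_n\le e^{-g(|n|-n_0)/2}\max_{|n'|<n_0}u_{n'}.\tag{4.3}$$
With (1.5) and elliptic regularity this gives $|u(\mathbf x)|\le C_ue^{-g|\mathbf x|/2}$.

For spectrally almost every $E$ there is a non-zero solution with $\|\chi_qu\|\le(1+|q|)^2$ [S; Section C.5], and it satisfies the assumption of this step for some $N_2$. Hence the spectrum in $I$ is pure point. The eigenvalues are dense by Proposition A.1.

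(5) Let $u^{(j)}$ be an orthonormal basis of eigenfunctions for $I$. Let $N(j)$ be the least $N\ge N_1$ with $\|u^{(j)}\|_{L_2(Q_N)}\ge e^{-N}$. By (4.3), if $N(j)=N$, then $\||\mathbf x|^ku^{(j)}\|\le C_kN^{\beta k}$, and half of the mass of $u^{(j)}$ lies in $Q_{CN^\beta}$. Since $\operatorname{tr}(\mathbf 1_Q\mathbf 1_I(R_\theta)\mathbf 1_Q)\le C|Q|$, there are at most $CN^{2\beta}$ such $j$.

For compactly supported $\psi$, minimality of $N(j)$ gives $|\langle u^{(j)},\psi\rangle|\le C_\psi e^{-N(j)}$. Thus
$$\sum_j|\langle u^{(j)},\psi\rangle|\,\||\mathbf x|^ku^{(j)}\|<\infty.$$
This proves the dynamical bound for every Borel subset of $I$. Compact sets of insulating energies are handled by a finite cover. $\square$

## 5. The rotation problem at small angles

In this section, constants do not depend on $\theta$ unless this is indicated.

**5.1. Proposition.** *There are $g\in(0,\kappa/6]$ and $c,\theta_0>0$ with the following property. If $\theta\in\Theta\cap(0,\theta_0)$, $E\in\mathcal U$ and $|\operatorname{Im}E|\ge e^{-c/\theta}$, then*
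$$\|P_nG_z(E)P_{n'}\|\le C(\theta)e^{-2g|n-n'|}\qquad\text{for all }z,n,n'.$$

**Proof.** Choose $\varepsilon_0\in(0,\frac14)$ with $3\varepsilon_0\|\nabla V\|_\infty\le\rho$, and put $\ell=\lfloor\varepsilon_0/\theta\rfloor$. Call $n$ a *barrier* if $\operatorname{dist}(z+n\omega,\mathbb Z^2)<\varepsilon_0$. In that case
$$|V(M_{-\theta}\mathbf x+z)-V(\mathbf x)|\le\rho\qquad\text{for }|\mathbf x-(0,n)|\le2\ell.$$
So on every disc of radius $\ell$ centred on the line $y=n$, the potential is within $\rho$ of a copy of $V$. Indeed, a disc either lies in one grain or lies in the region just described.

Let $u$ and $m$ be as in (1.6), and let $n\ge n'+\ell+1$ be a barrier. Cut $u$ off to each disc centred at a point of $\mathbb Z\times\{n\}$, and apply Lemma 1.1. Summing the squares, we obtain for small $\theta$
$$\|u\|_{L_2(|y-n|<2)}\le C\ell^Ce^{-\kappa\ell}m(n-\ell)\le e^{-\kappa\ell/2}m(n-\ell).$$
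If $|\operatorname{Im}E|\ge e^{-\kappa\ell/8}$, then (1.6) gives $m(n)\le e^{-\kappa\ell/4}m(n-\ell)$.

By unique ergodicity, barriers have density $\pi\varepsilon_0^2$, uniformly in $z$. An interval of length $r\ge r_0(\theta)$ therefore contains at least $\varepsilon_0^2r/\ell$ barriers at mutual distance at least $\ell$. Since $m$ is decreasing, it decays at rate $\kappa\varepsilon_0^2/4$. Take $g=\kappa\varepsilon_0^2/8$. $\square$

**Proof of Theorem 0.1.** Take $g$ from Proposition 5.1 and put $\eta=e^{-c/\theta}$. By Lemma 2.2, $\Psi_g=\Phi$ on $\mathcal U\cap\{|\operatorname{Im}E|\ge\eta\}$.

We have $\Phi,\Psi_g\le C$ on $\mathcal U$. By (1.4), $\Phi\ge-C$ at a fixed non-real point. So the Riesz mass and the $L_2$-norm of $\Phi$ on a fixed complex neighbourhood of $J$ are bounded uniformly in $\theta$.

Let $r=\eta^{1/4}$, and let $\Phi_r(E)$ be the mean of $\Phi$ over the disc of radius $r$ about $E\in J$. This disc meets the strip $|\operatorname{Im}E|<\eta$ in area at most $4r\eta$. The sub-mean value inequality and the Cauchy–Schwarz inequality give
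$$\Psi_g(E)\le\Phi_r(E)+Cr^{-2}(r\eta)^{1/2}=\Phi_r(E)+C\eta^{1/8}.$$
With $\nu$ the Riesz measure of $\Phi$, we also have
$$0\le\Phi_r(E)-\Phi(E)\le\int\log_+\frac r{|E-\lambda|}\,d\nu(\lambda),\qquad\text{hence}\qquad\int_J(\Phi_r-\Phi)\,dE\le Cr.$$
For small $\theta$, Chebyshev's inequality shows that (2.4) fails only on a set of measure at most $C\eta^{1/4}$. Let $\mathcal G$ be the set of $g$-insulating energies. It is open by Proposition 2.4, and Theorem 4.2 applies. $\square$

## 6. The absolutely continuous spectrum

Fix $\theta\in\Theta$. On $(a,b)$, the finite measure
$$\mu_z(\cdot)=\operatorname{tr}\big(\langle\mathbf x\rangle^{-2}\mathbf 1_{(\cdot)}(R(z))\langle\mathbf x\rangle^{-2}\big)$$
is equivalent to the spectral measure of $R(z)$. The set $\{\mu_z'>0\}$ is an essential support of its absolutely continuous part. For $E\in J$,
$$\mu_z'(E)=0\ \Longrightarrow\ r\,\|G_z(E+ir)P_0\|^2\to0\quad(r\downarrow0).\tag{6.1}$$
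Indeed, $G=G_1+iGwG_1$, and $\langle\mathbf x\rangle^2wG_1P_0$ is bounded by (1.2). So the quantity in (6.1) is at most $C$ times the Poisson integral of $\mu_z$, plus $Cr$.

The next two results are counterparts of theorems of Last and Simon [LS] and of Kotani and Simon [KS].

**6.1. Lemma.** *If $\mu_0'=0$ on a Borel set $X\subset J$, then for every $z$ we have $\mu_z'=0$ almost everywhere on $X$.*

**Proof.** By Egorov's theorem we may assume that (6.1), for $z=0$, holds uniformly on $X$. Let $f$ have compact support, and let $u=G_z(E+ir')f$. As $r'\downarrow0$, the quantity $r'\|u\|^2/\pi$ converges almost everywhere to the spectral density of $f$. It suffices to show that this density vanishes almost everywhere on $X$.

(1) Let $\varpi=\alpha^{1/2}e^{-\alpha|y-n|}$ with $0<\alpha\le\kappa/2$. We claim that, uniformly in $n$, $\alpha$ and small $r'$,
$$|\{E\in J:\|\varpi u\|>t\}|\le C_f/t,\qquad t\ge1.\tag{6.2}$$
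From $u=G_1f+iG_1wu$ we get
$$\|\varpi u\|\le C_f+C\|\varpi wu\|\le C_f+C\|Wu\|,\qquad W=\varpi w(R(z)+i)^{-1}.$$
Here $\|W\|_2\le C$. The vector $Wu$ is the Cauchy transform of the measure $W\mathbf 1_{(\cdot)}(R(z))f$, whose variation is at most $\|W\|_2\|f\|$. So (6.2) is the weak $(1,1)$ inequality for Cauchy transforms with values in a Hilbert space.

(2) Given $\varepsilon>0$, choose $r\le\varepsilon$ with $r\|G_0(E+ir)P_0\|^2\le\varepsilon/2$ on $X$. Here $G_0$ is the resolvent at phase $z=0$. By minimality there is a large $n$ such that $G:=G_z(E+ir)$ satisfies $r\|GP_{n-1}\|^2\le\varepsilon$ on $X$.

Put $v=\zeta_nu$ and $\phi=[-\Delta,\zeta_n]u$. Then $(R(z)-E-ir')v=\phi$, and so $v=G\phi+i(r'-r)Gv$. For $r'\le r$ it follows that
$$r'\|v\|^2=|\operatorname{Im}\langle\phi,v\rangle|\le r\|G\phi\|^2+r|\langle G^*\phi,v\rangle|.$$
Conjugation by a smoothed version of $e^{cr|y-n|}$ changes $R(z)$ by a first-order operator of size $O(cr)$. For small $c$, the resolvent identity therefore gives
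$$\|e^{cr|y-n|}G^*\phi\|\le C(\|G^*\phi\|+\|\phi\|)\le C(\varepsilon/r)^{1/2}\|\phi\|.$$
Hence
$$r'\|v\|^2\le\varepsilon\|\phi\|^2+C\sqrt\varepsilon\,\|\phi\|\,\|r^{1/2}e^{-cr|y-n|}u\|.$$
By (6.2) and interior estimates, the right side is at most $C\sqrt\varepsilon\,t^2$ outside a set of energies of measure $C_f/t$.

The part of $u$ below a suitable line $y=n_-<0$ is treated in the same way. By (6.2), the part between the two lines contributes $o(1)$ to $r'\|u\|^2$, in measure. Let $r'\to0$, then $\varepsilon\to0$, and then $t\to\infty$. $\square$

**6.2. Proposition.** *Almost every $E\in J$ with $\mu_0'(E)=0$ is $g$-insulating for all sufficiently small $g$.*

**Proof.** By Lemma 6.1 and Fubini's theorem, we may assume that $\mu_z'(E)=0$ for almost every $z$.

Near $J$, the function $\Phi$ is the sum of a harmonic function and the logarithmic potential of a finite measure on the real axis. At almost every $E$, the gradient of this potential is non-tangentially bounded. The potential is also increasing in $|\operatorname{Im}\lambda|$. So we may assume that $\Phi(E)$ is finite and that
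$$\Phi(\lambda)\le\Phi(E)+C_E|\lambda-E|\qquad\text{for }\lambda\text{ near }E.\tag{6.3}$$

By the Combes–Thomas estimate and Lemma 2.2, $\Psi_g=\Phi$ for $|\operatorname{Im}\lambda|\ge C_0g$, where $C_0\ge2$. Apply the maximum principle to $\Psi_g$ on a rectangle about $E$ of fixed width and of height $2C_0g$. Harmonic measure in this rectangle decays exponentially on the scale $g$. Thus (6.3) and $\Psi_g\le C$ yield
$$\Psi_g(\lambda)\le\Phi(E)+C_E'g\qquad\text{for }|\lambda-E|\le g.\tag{6.4}$$

Fix $\varepsilon\in(0,1)$ and put $r=\varepsilon g$. Let $|\lambda-E|=r$ and $|\operatorname{Im}\lambda|\ge\varepsilon r$. The resolvent identity gives
$$\|G_z(\lambda)P_0\|\le(1+2/\varepsilon)\|G_z(E+ir)P_0\|.$$
By (6.1) there is a number $\beta(g)=o(1/g)$ such that $\|G_z(\lambda)P_0\|^2<\beta(g)$ on an open set of phases of measure at least $\frac12$. Whenever $z+(n-1)\omega$ lies in this set, (1.6) gives
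$$m(n+1)^2\le C\beta(g)\big(m(n-2)^2-m(n+1)^2\big).$$
By unique ergodicity, such $n$ have density at least $\frac14$, uniformly in $z$. So $m$ decays at a rate of at least $c\log(1+1/(C\beta(g)))$, which exceeds $2g$ for small $g$. By Lemma 2.2, $\Psi_g(\lambda)=\Phi(\lambda)$.

The rest of the circle $|\lambda-E|=r$ has relative length at most $\varepsilon$. The sub-mean value inequality, (6.3) and (6.4) now give
$$\Psi_g(E)\le\Phi(E)+(C_E+C_E')\varepsilon g.$$
For small $\varepsilon$ this is (2.4). $\square$

**Proof of Theorem 0.2.** Exhaust $(a,b)$ by a sequence of compact intervals $J$. Let $\mathcal G_\theta$ be the union of the sets of $g$-insulating energies over these $J$ and all rational $g\le\kappa/6$. This set is open by Proposition 2.4. For almost every $\theta$, the operator $R_\theta$ is localized on it by Theorem 4.2, and so it carries no absolutely continuous spectrum. By Proposition 6.2, $\mu_0'>0$ almost everywhere on its complement. $\square$

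## 7. Further remarks

(1) "Almost every" cannot be replaced by "every". If $\cos\theta$ and $\sin\theta$ are rational, then $R_\theta$ is periodic in $y$. By Floquet theory it then has at most finitely many distinct eigenvalues in $J$. These angles are dense.

(2) We do not know whether absolutely continuous spectrum occurs in the gap for a set of angles of positive measure. It does occur on exponentially narrow intervals in one-dimensional adiabatic models [FKl], so the exceptional set in Theorem 0.1 may be needed for special potentials. Singular continuous spectrum outside $\mathcal G_\theta$ is not excluded either.

(3) Analyticity enters through Proposition 2.4 and Lemma 4.1. The analogue of Theorem 0.1 for Lipschitz potentials remains open.

## Appendix

The following analogue of the result of [G] is needed only for the density of the eigenvalues. The proof is a version of Thouless' pumping argument [T].

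**A.1. Proposition.** *If $\theta\in\Theta$, then $(a,b)\subset\sigma(R_\theta)$.*

**Proof.** Suppose that $E\in(a,b)\setminus\sigma(R_\theta)$. By minimality and continuity in $z$, the distance from $E$ to $\sigma(R(z))$ is bounded below uniformly in $z$. Let $P=\mathbf 1_{(-\infty,E)}(R(z))$ and $P^\perp=1-P$. A dot denotes the derivative in $z$ in the direction $M_{-\theta}(1,0)$.

Contour integration, the Combes–Thomas estimate and $P=P^2$ show that the blocks $\chi_q(\cdot)\chi_{q'}$ of $P$, $\dot P$ and $P\partial_xP$ decay exponentially in trace norm. As $x\to\pm\infty$, the blocks of $P$ and $\dot P$ approach those for the Fermi projections of the two crystals. On the right the limit of $\dot P$ is zero. On the left the projection $P_\ell$ satisfies $\dot P_\ell=[\partial_x,P_\ell]$.

We use the trace $\tau$ for covariant operators on the plane that are localized in $x$. For smooth $\chi(x)$ with $\chi'$ of compact support, put
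$$j(\chi)=\tau\big(P[[P,\chi],\dot P]\big)=\tau\big(P\chi P^\perp\dot PP+P\dot PP^\perp\chi P\big).$$
If $\chi$ itself has compact support, then $j(\chi)=\tau(\chi\dot P)=0$, because we integrate a derivative over $\mathbb T^2$. So for a step with $\int\chi'=1$, the number $j(\chi(\cdot-s))$ does not depend on $s$. Letting $s\to+\infty$ shows that it is zero.

Letting $s\to-\infty$, we may replace $P$ by $P_\ell$. With $B=P\partial_xP$, the operator under the trace becomes
$$-P\chi'P-P[\chi,B]P.$$
Now $[\chi,B]=[\chi,P]B+P[\chi,B]P+B[\chi,P]$. The left side has trace zero, since its diagonal blocks are commutators. The first and last terms on the right have trace zero, since $P[\chi,P]P=0$. Hence $j=-\tau(\chi'P_\ell)$.

This is minus the integrated density of states of $H$ at $E$. It is non-zero because $E>\inf\sigma(H)$, and we have a contradiction. $\square$
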